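# Thin spanning trees for all cuts without cost loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a point $x$ in the spanning tree polytope and arbitrary real costs $c$, we find in deterministic polynomial time a spanning tree of cost at most $c^\top x$ that crosses every cut at most a constant times as often as $x$ does. Blauth and Zenklusen proved this for laminar families of cuts and left the case of all cuts open. It follows that every fractional spanning tree is an efficiently computable convex combination of $O(1)$-thin trees.

## 1. Introduction

Let $G=(V,E)$ be a connected multigraph on $n\ge2$ vertices, $Q$ its spanning tree polytope, and $x\in Q$. An edge set $T$ is *$\kappa$-thin* with respect to $x$ if
$$|T\cap\delta(U)|\le\kappa\,x(\delta(U))\qquad\text{for all }U\subseteq V.$$

**Previous results.**

* For singleton cuts, Singh and Lau [SL] obtain cost at most $c^\top x$ with constant additive violation.
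* For a laminar family of cuts, Klein and Olver [KO] obtain constant thinness with a constant-factor loss in nonnegative costs. Blauth and Zenklusen [BZ] obtain thinness 26 with no cost loss.
* For all cuts, randomized rounding gives thinness $O(\log n/\log\log n)$ with high probability and expected cost $c^\top x$ [AGMOS, CVZ]. Anari and Oveis Gharan [AO] proved that $\mathrm{poly}(\log\log n)$-thin trees exist.
* Two 2026 preprints of OpenAI [OAI] prove the strong thin tree conjecture. As reported in [BZ], they construct $O(1)$-thin trees in deterministic polynomial time, with a constant-factor loss in cost.

Whether constant thinness on all cuts is possible without cost loss is left open in [BZ]. We show that it is.

**Theorem 1.** There are an absolute constant $\kappa$ and a deterministic polynomial-time algorithm that, given rational $x\in Q$ and $c\in\mathbb Q^E$, returns a spanning tree $T$ with
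$$c(T)\le c^\top x\qquad\text{and}\qquad |T\cap\delta(U)|\le \kappa\,x(\delta(U))\quad\text{for all }U\subseteq V.$$

**Corollary 2.** Given rational $x\in Q$, one can compute in polynomial time a distribution on $\kappa$-thin spanning trees with $\Pr[e\in T]=x_e$ for every edge $e$.

We do not optimize $\kappa$. For laminar families alone, the constant 26 of [BZ] is smaller than ours. The proof does not use [OAI].

**Method and credit.** We follow the strategy of [BZ], which builds on Linhares and Swamy [LS]. It reduces Theorem 1 to two tasks: finding a thin tree in the minimal face of $x$ (Section 4), and finding a thin forest that collects a constant fraction of a given prize (Section 5). Our contribution is to solve both tasks for all cuts.

The main new tools are a covering lemma for paths in metric spaces (Lemma 6) and a walk through faces of $Q$ that makes this lemma applicable (Lemma 8). The geometry is in the spirit of the analyst's travelling salesman theorem [Jon, Schu] and of potential arguments for light spanners [LeS]. Adding a matrix that is small on cuts before applying a Kadison–Singer theorem is an idea of [AO]. Repeated halving with summable losses is standard, and to my knowledge is also used in [OAI]. The sampling in Section 5 follows the idea of quasi-uniform sampling [Var].

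## 2. Preliminaries

All implicit constants are absolute. For an edge $e=ab$, oriented arbitrarily, put $b_e=\mathbf 1_a-\mathbf 1_b$. Cuts have $\emptyset\ne U\ne V$, so $x(\delta(U))\ge1$.

### Faces and groups

Let $y\in Q$. A nonempty set $S\subseteq V$ is *tight* if $y(E[S])=|S|-1$. Compute a maximal laminar family of tight sets. It contains $V$ and all singletons.

For a non-singleton member $S$, let $G_S$ be the multigraph whose vertices are the children of $S$ and whose edge set $E_S$ consists of the edges of $\operatorname{supp}y$ joining different children. Let $n_S+1$ be the number of children. Then $y|_{E_S}$ lies in the spanning tree polytope of $G_S$. By maximality, its only tight sets there are the singletons and the whole vertex set. This has three consequences.

* The minimal face $\Phi(y)$ of $Q$ containing $y$ is the product of the spanning tree polytopes of the graphs $G_S$.
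* Every $h$ supported on $\operatorname{supp}y$ with $h(E_S)=0$ for all $S$ is a feasible direction at $y$ in $\Phi(y)$.
* $G_S$ has no cut vertex, since both sides of one would be tight.

Repeatedly remove from $G_S$ a vertex $C$ of current $y$-degree less than 2. One exists because any $m$ vertices span $y$-mass at most $m-1$. The edges removed with $C$ form the *group* of $C$. The groups partition $\operatorname{supp}y$, and each has $y$-mass at most 2. A set with at most one edge per group is a forest in every $G_S$: the first removed vertex of a cycle would have two cycle edges in its group.

### A tractable cone containing the cuts

For $X\succeq0$ with $X\mathbf 1=0$, write $\|v\|_X^2=v^\top Xv$ and $d(a,b)=\|\mathbf 1_a-\mathbf 1_b\|_X^2$. Let $\mathcal K$ be the cone of such $X$ for which $d$ satisfies the triangle inequality. Write $d(z)=\sum_e z_e\,d(e)$ for an edge vector $z$, and similarly for edge multisets.

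For a cut $U$, the *cut matrix* $X_U\in\mathcal K$ is the outer square of $\mathbf 1_U-\frac{|U|}{n}\mathbf 1$. For this matrix, $d(z)=z(\delta(U))$.

Convex programs below are solved to small additive error by the ellipsoid method [GLS]. We leave slack for this error.

### Cited tools

**(T1)** [EJ] Given rational symmetric matrices $A_i$ of rank at most one, one can find in deterministic polynomial time signs $s_i$ with $\|\sum s_iA_i\|\le13\|\sum A_i^2\|^{1/2}$. Existence of such signs is due to [KLS].

**(T2)** [AGMOS] Given a positive rational point $y$ of a spanning tree polytope and $\varepsilon>0$, one can find positive rational conductances $\lambda$ whose Laplacian $L_\lambda$ satisfies $\lambda_e b_e^\top L_\lambda^{+}b_e\le(1+\varepsilon)y_e$ for all $e$. The running time is polynomial in the input size and $1/\varepsilon$.

**(T3)** [KW, Kha] For finitely many vectors spanning a space of dimension $m$, there is a probability distribution $\mu$ on them such that each vector $v$ satisfies $vv^\top\preceq2m\sum_{v'}\mu_{v'}v'v'^\top$. For rational vectors, $\mu$ can be found in polynomial time.

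**(T4)** [Schr] A nonnegative edge vector dominates a point of the spanning tree polytope if and only if every partition of the vertices into $m$ parts is crossed by mass at least $m-1$.

We use (T1) through bit-by-bit rounding [LSV]. Put $C_0=10^6$.

**Lemma 3.** Let $y\ge0$, $\Delta>0$ and $0<\varepsilon<1$. For $i=1,2$, suppose $v_e^{(i)}v_e^{(i)\top}\preceq D^{(i)}$ for all $e$. Assume all data are rational. In polynomial time one can find $\hat y\in\Delta\mathbb Z_{\ge0}^E$ with $|\hat y_e-y_e|<\Delta$ such that, for $i=1,2$,
$$\pm\sum_e(\hat y_e-y_e)v_e^{(i)}v_e^{(i)\top}\preceq\varepsilon\sum_ey_ev_e^{(i)}v_e^{(i)\top}+\frac{C_0\Delta}{\varepsilon}D^{(i)}.$$

*Proof.* Put $M^{(i)}=\sum y_ev_e^{(i)}v_e^{(i)\top}+C_0\Delta\varepsilon^{-2}D^{(i)}$. After a rational change of coordinates on its range, $I/4\preceq M^{(i)}\preceq I$. Let $A_e$ be the outer square of the concatenation $(v_e^{(1)},v_e^{(2)})$. Then $\|A_e\|\le2\varepsilon^2/(C_0\Delta)$ and $\sum y_eA_e\preceq2I$.

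Choose $q$ with $2^q\ge|E|$ and round $y$ down to multiples of $\Delta2^{-q}$. This changes $\sum y_eA_e$ by at most $2\varepsilon^2/C_0$ in norm.

For $\tau=\Delta2^{-q},\dots,\Delta/2$, add $\pm\tau$ to each coordinate that is an odd multiple of $\tau$, with signs from (T1). While the current sum is at most $3I$, this changes it by at most $13\sqrt{6\varepsilon^2\tau/(C_0\Delta)}$.

All these changes total less than $\varepsilon/4$, so the bound $3I$ persists. Restricting to the two diagonal blocks proves the lemma. ∎

## 3. Paths in metric spaces

Fix a nonzero $X\in\mathcal K$ with pseudometric $d$, an ordering $V=\{1,\dots,n\}$, a number $0<\eta\le1/64$, and a number $\Lambda\ge\sum_i d(i,i+1)$.

Identify vertices with point masses. Extend $d$ to probability vectors on $V$ by the transportation distance. For a vertex $a$ we then have $d(a,u)=\sum_iu_i\,d(a,i)$. Convexity gives
$$\|u-w\|_X^2\le d(u,w).\tag{1}$$
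The function $f_{uw}=\frac12\big(d(\cdot,w)-d(\cdot,u)\big)$ is 1-Lipschitz, and $f_{uw}(u)-f_{uw}(w)=d(u,w)$. For vertices $a,b$, polarization gives
$$f_{uw}(a)-f_{uw}(b)=(\mathbf 1_a-\mathbf 1_b)^\top X(u-w).\tag{2}$$

Let $\gamma$ be the piecewise linear curve on $[1,n]$ with $\gamma(i)=\mathbf 1_i$, and let $\Gamma$ be its image. Its length is at most $\Lambda$. The *diameter* of a parameter interval means the diameter of its image.

The *window* $W_r(t)$ is the closed interval that extends from $t$ in each direction until $\gamma$ first reaches distance $r$ from $\gamma(t)$, or until the curve ends.

A *scale* is a power of two between the least positive distance in $V$ and $16\Lambda$. A pair $a,b\in V$ with $d(a,b)>0$ has the scale $r$ determined by $r/8<d(a,b)\le r/4$.

A *marking* $N$ assigns a finite set $N_r\subseteq\Gamma$ to each scale $r$. It is *light* if
$$\sum_rr|N_r|\le\eta^{-O(1)}\Lambda.$$
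A *chord* of $N$ is a pair $u,w\in N_r$ with $d(u,w)\le2r$, for some $r$. Applying (T3) at each scale and using (1), we obtain $D\succeq0$ with
$$(u-w)(u-w)^\top\preceq D\ \text{ for every chord},\qquad\langle D,X\rangle\le4\sum_rr|N_r|.\tag{3}$$

We use two potentials:

* $\mathsf H(\rho)$ is the infimum of the sum of diameters over finite covers of $\Gamma$ by subsets of diameter at most $\rho$.
* $\mathsf P(\rho)$ is the infimum of $\sum_j d(\gamma(t_{j-1}),\gamma(t_j))$ over partitions of $[1,n]$ into intervals $[t_{j-1},t_j]$ of diameter at most $\rho$.

We call $\rho$ the *mesh*. Both potentials are nonincreasing with values in $[0,\Lambda]$. Hence, for either potential $\mathsf F$ and $0<\alpha<\beta$,
$$\sum_r\big(\mathsf F(\alpha r)-\mathsf F(\beta r)\big)\le\Lambda\lceil\log_2(\beta/\alpha)\rceil.\tag{4}$$
We also use the following observation. If a 1-Lipschitz function takes every value in an interval of length $\ell$ on some set, then any cover of that set has total diameter at least $\ell$.

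**Lemma 4 (nets).** For every light marking $Y$ there is a light marking $N$ such that each point of $\Gamma$ within $r/\eta$ of $Y_r$ is within $\eta r$ of $N_r$.

*Proof.* Among the points within $r/\eta$ of $Y_r$, let $N_r$ be a maximal set with pairwise distances greater than $\eta r$. If $|N_r|\le1$, then $|N_r|\le|Y_r|$.

Otherwise take a cover of mesh $\eta r/3$. For each $u\in N_r$, the sets meeting the ball $B(u,\eta r/3)$ have total diameter at least $\eta r/3$, because $\Gamma$ is connected and leaves this ball. No set meets two such balls. Replace all these sets by the balls of radius $2r/\eta$ about the points of $Y_r$. This gives
$$|N_r|\,\eta r/3\le\mathsf H(\eta r/3)-\mathsf H(4r/\eta)+4r|Y_r|/\eta.$$
Sum over $r$ using (4). ∎

**Lemma 5 (flatness).** There is a light marking $Y$ such that, whenever $d(\gamma(t),Y_r)>3r$, the following hold.

**(F1)** For $t_1\le t_2\le t_3$ in $W_r(t)$,
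$$d(\gamma(t_1),\gamma(t_2))+d(\gamma(t_2),\gamma(t_3))\le d(\gamma(t_1),\gamma(t_3))+\eta^2r.$$

**(F2)** Every point of $\Gamma$ within $r/2$ of $\gamma(t)$ is within $\eta r$ of $\gamma(W_r(t))$.

*Proof.* Put $\gamma(1)$ and $\gamma(n)$ in every $Y_r$. This has weight $O(\Lambda)$.

Call $[t_1,t_3]$ *bent* if it has diameter at most $2r$ and some $t_2$ in it violates the inequality in (F1). Consider $m$ disjoint bent intervals and a partition of mesh $\rho=\eta^2r/16$.

Each bent interval has diameter greater than $\eta^2r/2$, so it contains partition points. Let $s_1,s_3$ be the first and last of them. There is a partition point $s_2\in[s_1,s_3]$ such that $d(\gamma(s_i),\gamma(t_i))\le\rho$ for $i=1,2,3$. Deleting the partition points strictly between $s_1$ and $s_3$ saves at least $\eta^2r-6\rho\ge\eta^2r/2$. Thus
$$m\,\eta^2r/2\le\mathsf P(\eta^2r/16)-\mathsf P(2r).$$
Take a maximal disjoint family of bent intervals and add one image point of each to $Y_r$. By (4), $Y$ stays light. A window containing a bent interval meets a chosen one, so its centre is within $3r$ of $Y_r$. This gives (F1).

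Next consider the times $t$ with $d(\gamma(t),Y_r)>3r$ that violate (F2). Choose a maximal set of them whose images have pairwise distances greater than $3r$, and let $m'$ be its size. Take a cover of mesh $\eta^2r$. Fix a chosen $t$ and a point $u$ witnessing the violation.

Both ends of $W_r(t)$ are at distance $r$ from $\gamma(t)$. By (F1), the sets meeting $\gamma(W_r(t))$ therefore have total diameter at least $2r-\eta^2r$. The sets meeting $B(u,\eta r/2)$ are different from these and have total diameter at least $\eta r/2$.

All these sets lie in $B(\gamma(t),r+\eta^2r)$. Replacing them by this ball saves at least $\eta r/2-3\eta^2r\ge\eta r/4$. The balls for different chosen times are disjoint, so
$$m'\eta r/4\le\mathsf H(\eta^2r)-\mathsf H(3r).$$
Add the images of the chosen times to $Y_r$. The marking stays light by (4), and maximality gives (F2). ∎

The next lemma assigns a chord to each pair of vertices in a prescribed ball. The chord may be much longer than the pair. The important feature is that the second error bound is nevertheless relative to the length of the pair.

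**Lemma 6 (chord cover).** Let $q_i\in V$ and $R_i\ge0$ be finitely many centres and radii with $\sum_iR_i\le\Lambda$. There is a light marking $N$ with the following property. If $a,b\in V$ satisfy $d(a,q_i)\le R_i$ and $0<d(a,b)\le R_i$, then some chord $(u,w)$ of $N$ satisfies
$$d(a,u)+d(b,w)=O(\eta R_i),\qquad f_{uw}(a)-f_{uw}(b)\ge(1-O(\eta))\,d(a,b).$$

*Proof.* Take $Y$ from Lemma 5, and add $q_i$ to $Y_r$ for all scales $r\le8R_i$. It remains light. Let $N'$ be given by Lemma 4 for $Y$. Fix one parameter time for each point of each $N'_r$.

*Construction.* We build a set of *breakpoints* in $[1,n]$ and a family of closed intervals called *tops*. Initially the breakpoints are $1,n$ and the only top is $[1,n]$. Process the scales $r$ in decreasing order, with two steps per scale.

1. For the time $t$ of each point of $N'_r$, make both ends of $W_r(t)$ breakpoints. Then make a top of every interval between consecutive breakpoints that has diameter at most $2r$.
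2. Consider an interval $J=[t,t']$ containing no breakpoint. Let $u,w$ be the images of the left and right ends of the smallest top containing $J$. Define the *deficit* of $J$ as
$$d(\gamma(t),\gamma(t'))-\big(f_{uw}(\gamma(t))-f_{uw}(\gamma(t'))\big).$$
Choose a maximal disjoint family of such intervals with diameter at most $2r$ and deficit greater than $\eta r$. Then make them tops, and make their ends breakpoints.

A new top has no earlier breakpoint in its interior. So any two tops are nested or have disjoint interiors, and the parent of a top never changes.

Consider a top whose ends have images $u,w$. Replace the segment $uw$ by the polygon through the ends of the top's children. The function $f_{uw}$ drops by exactly $d(u,w)$ along this polygon, and on each side it drops by at most the side's length. The length therefore increases by at least the total deficit of the children created in step 2.

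Carrying out these replacements from the root downwards produces an inscribed polygon, of length at most $\Lambda$. Hence, if step 2 chooses $m_r$ intervals at scale $r$, then $\sum_r\eta r\,m_r\le\Lambda$. This argument also shows that the maximal families are finite.

Let $Y^*_r$ consist of the images of all breakpoints present after scale $r$. A breakpoint created at scale $r$ contributes at most $2r$ to the weight of $Y^*$. At most $2|N'_r|+2m_r$ breakpoints are created at that scale. So $Y^*$ is light. Let $N''$ be given by Lemma 4 for $Y^*$, and put $N=N'\cup Y^*\cup N''$. The ends of every top form a chord of $N$.

*Covering a pair.* Let $a,b$ have scale $r$, so $r<8d(a,b)\le8R_i$.

Suppose first that $a$ is within $r/(2\eta)$ of $Y_r\cup Y_r^*$. Then there are $u,w\in N_r$ within $\eta r$ of $a,b$ respectively. They form a chord, and
$$f_{uw}(a)-f_{uw}(b)\ge d(u,w)-2\eta r\ge d(a,b)-4\eta r.$$
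Both conclusions follow.

Otherwise, let $s>r$ be the smallest scale above $r$ with $d(a,Y_s)\le s/(2\eta)$. Since $q_i$ is marked at all scales up to $8R_i$, this scale exists and $s\le4\eta R_i$. Let $t_s$ be the time of a point of $N'_s$ within $\eta s$ of $a$.

For $\rho=s/2,s/4,\dots,r$, we find a time $t_\rho\in W_\rho(t_{2\rho})$ with $d(\gamma(t_\rho),a)\le\eta\rho$. Such a time exists by (F2), because $\gamma(t_{2\rho})$ is within $2\eta\rho$ of $a$ and hence more than $3\rho$ from $Y_\rho$. In the last step, (F2) also gives $t'\in W_r(t_{2r})$ with $d(\gamma(t'),b)\le\eta r$.

Let $J$ be the interval between $t_r$ and $t'$. It has diameter at most $2r$. On the union of the windows just used, $\gamma$ stays within $s/2+s/4+\dots+r<s$ of $\gamma(t_s)$. Hence $J\subseteq W_s(t_s)$.

Since $d(a,Y_r^*)>5r$, the interval $J$ contains no breakpoint present after scale $r$ and meets no interval chosen in step 2 at that scale. By maximality, its deficit in that step is at most $\eta r$. Moreover, step 1 at scale $s$ placed $J$ inside a top of diameter at most $2s$. So the top defining this deficit has diameter at most $2s$.

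Let $(u,w)$ be the chord of that top, ordered in the same way as $(t_r,t')$. Using $f_{wu}=-f_{uw}$ if necessary, we get
$$d(a,u)+d(b,w)\le4s+2\eta r,\qquad f_{uw}(a)-f_{uw}(b)\ge d(a,b)-5\eta r.\qquad∎$$

## 4. A thin tree in the minimal face

**Proposition 7.** Given $x\in Q$, one can find in polynomial time an $O(1)$-thin spanning tree in $\Phi(x)$.

The proof iterates the following lemma.

**Lemma 8.** There is a constant $c_1$ such that the following holds for $0<\varepsilon\le1/10$ and $k\ge\varepsilon^{-c_1}$. Suppose $z$ dominates a point of $\Phi(x)$ and all nonzero entries of $z$ are at least $1/k$. In time polynomial in $k$ and the input size, one can find $z'$ such that:

* $z'$ dominates a point of $\Phi(x)$;
* all nonzero entries of $z'$ are at least $2/k$;
* $z'(\delta(U))\le(1+O(\varepsilon))\,z(\delta(U))$ for all $U$.

*Proof of Proposition 7.* Start with $z_e=\lceil kx_e\rceil/k$, where $k$ is the least power of two that is at least $|E|$. This at most doubles each cut value. Apply Lemma 8 with $k=2^j$ and $\varepsilon=j^{-2}$, decreasing $j$ as long as it exceeds a suitable constant $j_0$.

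The product of the losses is bounded. The final vector $z$ dominates a point of $\Phi(x)$, so its support contains a tree $T$ of that face. Every edge of $T$ has $z_e\ge2^{-j_0}$, so $|T\cap\delta(U)|\le2^{j_0}z(\delta(U))$. ∎

The rest of this section proves Lemma 8. Put $\Delta=2/k$.

### 4.1 An inequality satisfied by cuts

Let $y\in Q$, with graphs $G_S$ as in Section 2. Choose a connected spanning subgraph $F_S$ of $G_S$ that has no cut vertex and at most $2n_S$ edges. For $n_S=1$ take one edge. Otherwise take an ear decomposition and omit the single-edge ears. Let $F=\bigcup_SF_S$.

For each child $C$ of $S$, fix a vertex $q_C\in C$ incident with an edge of $F_S$. Define
$$o_C(d)=\max\{(d(a,q_C)-d(e))_+ : e\in E_S\text{ has the endpoint }a\in C\}.$$

**Claim A.** Every cut matrix satisfies
$$\sum_Co_C(d)\le3\,d(F).\tag{5}$$

*Proof.* Call a set *split* if it meets both sides of the cut. We have $o_C\le1$, and $o_C=0$ unless $C$ is split. Let $\sigma_S$ be the number of split children of $S$.

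Suppose $C$ is the only split child of $S$ and no edge of $F_S$ is cut. Since $F_S-C$ is connected, all the other children lie on one side. So does $q_C$. Any edge of $E_S$ with an endpoint in $C$ on the opposite side is then cut, and therefore $o_C=0$. It follows that in all cases
$$\sum_{C\text{ child of }S}o_C\le2(\sigma_S-1)_++d(F_S).$$
The split members of the laminar family form a rooted tree. Thus $\sum_S(\sigma_S-1)_+$ is less than the number of minimal split members. Each minimal split member $S$ has $d(F_S)\ge1$. Summing over $S$ proves (5). ∎

The left side of (5) is convex and positively homogeneous in $X$. So
$$\mathcal K_y=\{X\in\mathcal K:\ (5)\text{ holds and }d(z)=1\}$$
is a compact convex set with an efficient separation oracle. It contains a positive multiple of every cut matrix.

### 4.2 Choosing a direction

Suppose $y\in\Phi(x)$ and $\operatorname{supp}y\subseteq\operatorname{supp}z$. Suppose also that we have matrices $W_e\succeq b_eb_e^\top$. Sums over $e$ below range over $\operatorname{supp}y$. A *move* consists of:

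* a vector $h$ supported on $\operatorname{supp}y$, with $\|h\|_1\le2n$ and $h(E_S)=0$ for all $S$;
* for each $e$, a difference $v_e$ of two probability vectors on $V$;
* a matrix $D$ with $D\mathbf 1=0$ and $D\succeq v_ev_e^\top$ for all $e$.

Its value at $X$ is
$$\Psi(X)=\sum_eh_e\langle W_e,X\rangle+\sum_ey_e\|v_e-b_e\|_X^2+2\Delta\sum_eb_e^\top X(b_e-v_e)+\frac{C_0\Delta}{\varepsilon}\langle D,X\rangle.$$
The last three terms are the errors that rounding will incur in Section 4.4.

**Claim B.** One can compute a move such that every cut matrix $X$ satisfies
$$\Psi(X)\le\varepsilon\sum_ey_e\langle W_e,X\rangle+2\varepsilon\,d(z).\tag{6}$$

*Proof.* First fix $X\in\mathcal K_y$. Put
$$w_e=\langle W_e,X\rangle\ge d(e),\qquad\pi_S=\max_{e\in E_S}w_e,\qquad\Pi=\sum_Sn_S\pi_S.$$
In each $E_S$, let $h$ transfer mass $\varepsilon n_S$ from an edge maximizing $w$ to an edge minimizing $w$. Since $y(E_S)=n_S$,
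$$\sum_eh_ew_e\le\varepsilon\sum_ey_ew_e-\varepsilon\Pi.\tag{7}$$

Any tree in $\Phi(y)$ has $d$-length at most $\Pi$. Its preorder gives an ordering of $V$ of length at most $2\Pi$. For each child $C$ of $S$, put $R_C=o_C(d)+\pi_S$. Since $d(F)\le2\Pi$, inequality (5) gives $\sum_CR_C\le8\Pi$.

An edge $e$ in the group of $C$ has $d(e)\le R_C$, and its endpoint in $C$ is within $R_C$ of $q_C$. Apply Lemma 6 with $\Lambda=8\Pi$. Let $v_e=\pm(u-w)$ be the resulting chord, with the sign matching the orientation of $b_e$. If $d(e)=0$, take $v_e=0$. Take $D$ from (3). By (1) and (2),
$$\|v_e-b_e\|_X^2=O(\eta R_C),\qquad b_e^\top X(b_e-v_e)\le O(\eta)\,d(e).$$

Each group has $y$-mass at most 2, and $\Delta\le2z_e$ on $\operatorname{supp}y$. So the last three terms of $\Psi(X)$ total at most
$$O(\eta)\Pi+O(\eta)\,d(z)+\frac{\eta^{-O(1)}}{\varepsilon k}\Pi.$$
Take $\eta$ to be a small constant multiple of $\varepsilon$, and $c_1$ large. Then this is at most $\varepsilon\Pi+\varepsilon d(z)$. Together with (7), this proves (6) for the fixed $X$, with $\varepsilon d(z)$ to spare.

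The set of moves is convex. The difference of the two sides of (6) is convex in the move and linear in $X$, and $\mathcal K_y$ is compact. By the minimax theorem, the infimum over moves of its maximum over $\mathcal K_y$ is at most $-\varepsilon$. Solving this convex program to additive error $\varepsilon$ gives the required move.

The search may be restricted to $D$ of polynomially bounded trace. Indeed, summing (6) over singleton cuts gives such a bound when $z$ and the $W_e$ are polynomially bounded, as they are in our application. ∎

### 4.3 The walk

Start at time 0 with a point $y\in\Phi(x)$ satisfying $y\le z$, and with $W_e=b_eb_e^\top$. Until time 1, repeat the following.

Compute the graphs $G_S$ for the current $y$, and a move from Claim B. Take the largest step $s\le\varepsilon/(8n)$ that does not pass time 1 and keeps $y+sh\in\Phi(y)$. Advance time by $s$ and update
$$y\leftarrow y+sh,\qquad W_e\leftarrow W_e+s(v_e-b_e)(v_e-b_e)^\top.$$

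The face $\Phi(y)$ and the support of $y$ only shrink. Every step shorter than $\varepsilon/(8n)$, except possibly the last, reduces the dimension of the face. So there are at most $8n/\varepsilon+|E|+1$ steps. Moves are computed to a fixed polynomial precision, so each step adds only polynomially many bits to a common denominator of the data.

Fix a cut matrix $X=X_U$. Let $M$ be $\sum_ey_e\langle W_e,X\rangle$ plus the integral, over elapsed time, of the last two terms of $\Psi$. Every summand of those two terms is nonnegative, because $b_e^\top\mathbf 1_U\in\{0,\pm1\}$ and $|v_e^\top\mathbf 1_U|\le1$.

Initially $M\le d(z)$. Using (6) and $d(z)\ge1$, a step increases $M$ by
$$s\Psi(X)+s^2\sum_eh_e\|v_e-b_e\|_X^2\le s\Psi(X)+8ns^2\le s\varepsilon\,(M+3d(z)).$$
Hence at time 1 we have $M\le(4e^\varepsilon-3)\,d(z)$.

From now on $y$ denotes the final point. Let $\bar D$ be the time average of $D$, and let $\bar v_e$ be the time average of $v_e$ for $e\in\operatorname{supp}y$. Convexity gives $\bar v_e\bar v_e^\top\preceq\bar D$. Put
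$$\beta_e=b_e^\top\mathbf 1_U,\qquad\nu_e=\bar v_e^\top\mathbf 1_U,\qquad g_e=\beta_e(\beta_e-\nu_e)\ge0.$$
By convexity again,
$$\langle W_e,X\rangle\ge\beta_e^2+(\nu_e-\beta_e)^2=\nu_e^2+2g_e.$$
Therefore every cut satisfies
$$\sum_ey_e(\nu_e^2+2g_e)+2\Delta\sum_eg_e+\frac{C_0\Delta}{\varepsilon}\langle\bar D,X_U\rangle\le(1+O(\varepsilon))\,z(\delta(U)).\tag{8}$$

### 4.4 Rounding

Apply (T2) in each $G_S$ for the final $y$. Let $L$ be the direct sum of the resulting Laplacians. Let $b'_e$ be the incidence vector of $e$ in the disjoint union of the graphs $G_S$. Put
$$\tilde y_e=\lambda_e b_e'^\top L^+b_e'\le(1+\varepsilon)y_e.$$
Choose a rational multiple $a_e$ of $b'_e$ with $1-\varepsilon\le a_e^\top L^+a_e\le1$. Then
$$a_ea_e^\top\preceq L,\qquad(1-\varepsilon)L\preceq\sum_e\tilde y_ea_ea_e^\top\preceq L.$$
Apply Lemma 3 to $\tilde y$ with the two families $(\bar v_e,\bar D)$ and $(a_e,L)$. Let $\hat y$ be the result.

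*Cuts.* Since $\beta_e^2\le\nu_e^2+2g_e$ and $\hat y_e\le\tilde y_e+\Delta$,
$$\hat y(\delta(U))\le(1+\varepsilon)\sum_e\tilde y_e(\nu_e^2+2g_e)+2\Delta\sum_eg_e+\frac{C_0\Delta}{\varepsilon}\langle\bar D,X_U\rangle.$$
By (8), this is at most $(1+O(\varepsilon))\,z(\delta(U))$.

*Connectivity.* For large $c_1$ we have $C_0\Delta/\varepsilon\le\varepsilon$, so
$$\sum_e\hat y_ea_ea_e^\top\succeq(1-3\varepsilon)L.$$
Take a partition of the vertices of some $G_S$ into $m$ parts. The functions on $G_S$ that are constant on each part form, modulo constants, a space of dimension $m-1$. Let $\phi_1,\dots,\phi_{m-1}$ be an $L$-orthonormal basis of it.

The sum $\sum_j(a_e^\top\phi_j)^2$ vanishes unless $e$ crosses the partition. It is always at most $a_e^\top L^+a_e\le1$. Evaluating the last display at each $\phi_j$ and summing shows that the crossing edges have $\hat y$-mass at least $(1-3\varepsilon)(m-1)$.

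By (T4), $z'=\hat y/(1-3\varepsilon)$ dominates a point of $\Phi(y)\subseteq\Phi(x)$. Its nonzero entries are at least $\Delta$. This proves Lemma 8. ∎

## 5. A thin forest collecting a prize

**Proposition 9.** There is an absolute constant $\alpha\in(0,1]$ with the following property. Given $x\in Q$ and $p\ge0$, one can find in polynomial time an $O(1)$-thin set $I\subseteq\operatorname{supp}x$ that has at most one edge in each group of $x$ and satisfies $p(I)\ge\alpha\,p^\top x$.

Again we iterate a halving step.

**Lemma 10.** Let $H$ be an edge multiset on $V$, partitioned into groups, with prizes $p\ge0$. Let $P$ be any Hamiltonian path in the complete graph on $V$, and let $0<\varepsilon\le1/10$. In time polynomial in the input size and $1/\varepsilon$, one can find $H'\subseteq H$ such that, for all cuts $U$ and groups $g$,
$$\begin{aligned}
p(H')&\ge(\tfrac12-2\varepsilon)\,p(H),\\
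|H'\cap\delta(U)|&\le(\tfrac12+O(\varepsilon))\,|H\cap\delta(U)|+\varepsilon^{-O(1)}|P\cap\delta(U)|,\\
|H'\cap g|&\le(\tfrac12+\varepsilon)\,|g|+\varepsilon^{-O(1)}.
\end{aligned}$$

*Proof of Proposition 9.* Let $P$ be a preorder of the tree from Proposition 7. It crosses each cut at most twice as often as that tree, so $|P\cap\delta(U)|=O(x(\delta(U)))$.

Let $2^J$ be the least power of two that is at least $|E|$. Let $H_J$ contain $\lceil2^Jx_e\rceil$ copies of each edge $e$, each with the group and prize of $e$. For $j=J,\dots,1$, obtain $H_{j-1}$ from $H_j$ by Lemma 10 with $\varepsilon_j=1/(20j^2)$.

After division by $2^J$, the multiset $H_J$ has cut values at most $2x(\delta(U))$, group sizes at most 3, and prize at least $p^\top x$. Both $\sum_j\varepsilon_j$ and $\sum_j2^{-j}\varepsilon_j^{-O(1)}$ converge. Hence $H_0$ is $O(1)$-thin, has $O(1)$ edges in each group, and has prize at least $p^\top x/2$. Keep an edge of largest prize from each group that $H_0$ meets. ∎

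The rest of this section proves Lemma 10. Number $V$ along $P$.

### 5.1 Schemes

A *scheme* specifies a family of intervals $[i,j]$ with $i<j$ in $V$, called *gaps*. Any two gaps are nested or have disjoint interiors. The scheme also specifies a matrix $D\succeq0$, and gives each edge $e=ab$ of $H$ one of two types.

* A *straight* edge has a *run* of gaps $[i_0,i_1],\dots,[i_{m-1},i_m]$, with $1\le m\le2/\eta$. The two ends $i_0,i_m$ are labelled $a^*,b^*$ in some order. Put
$$t_e=\sum_ld(i_{l-1},i_l),\qquad s_e=d(a,a^*)+d(b,b^*).$$
* A *spectral* edge has a vector $v_e\perp\mathbf 1$ with $v_ev_e^\top\preceq D$.

Here $\eta$ is a sufficiently small constant multiple of $\varepsilon^2$. For a fixed scheme, $t_e$ and $s_e$ are linear functions of $X$, and $t_e+s_e\ge d(e)$ on $\mathcal K$. Define
$$\operatorname{cost}(X)=\sum_{e\text{ straight}}(t_e+2s_e-d(e))+\sum_{e\text{ spectral}}\|v_e-b_e\|_X^2+\langle D,X\rangle.$$
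Every term is nonnegative on $\mathcal K$.

**Claim C.** For some $K=\varepsilon^{-O(1)}$, given a nonzero rational $X\in\mathcal K$, one can compute a scheme with $\operatorname{cost}(X)\le\varepsilon^2d(H)+K\,d(P)$. Its cost function has polynomially bounded coefficients.

*Proof.* Use Section 3 with $\Lambda=d(P)$. Starting from $V$, build nested sets $B_r$ in increasing order of scale. To obtain $B_r$, scan the preceding set from left to right. Keep vertex 1, and then keep each vertex at distance greater than $\eta r$ from the last kept vertex.

By induction, every vertex is within $2\eta r$ of the last element of $B_r$ at or before it. The gaps are the intervals between consecutive elements of the sets $B_r$.

Call an edge of scale $r$ straight if it has a run of at most $2/\eta$ consecutive gaps of $B_r$ with
$$t_e+2s_e\le d(e)+15\eta r.$$
This can be tested by enumeration. Let $Y$ be the marking of Lemma 5. We show that an edge $e=ab$ of scale $r$ is straight whenever $d(a,Y_r)>3r$.

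By (F2), some time in $W_r(a)$ has its image within $\eta r$ of $b$. The function $d(\gamma(\cdot),b)$ is affine between consecutive integers. So we can move from this time to an integer $a'$ without increasing the function. During the motion the distance from $a$ stays below $r$, so $a'\in W_r(a)$.

Write $\{a,a'\}=\{a_1,a_2\}$ with $a_1<a_2$. Take the run from the last element $i_0$ of $B_r$ at or before $a_1$ to the last element $i_m$ at or before $a_2$. Then $s_e\le5\eta r<d(e)$, and in particular $m\ge1$.

By (F1), the polygon $a_1,i_1,\dots,i_m,a_2$ has length at most $d(a,a')+m\eta^2r$. Its length is at least $(m-1)\eta r$, and $d(a,a')\le r/2$. Hence $m\le2/\eta$. It follows that $t_e\le d(e)+5\eta r$, so $e$ is straight.

Make all other edges spectral, with $v_e=0$ if $d(e)=0$. By Lemma 4, there is a light marking $N$ such that the endpoints of spectral edges of scale $r$ are within $\eta r$ of $N_r$.

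Greedily choose a maximal subset $\hat N_r$ of these endpoints with pairwise distances greater than $2\eta r$. Then $|\hat N_r|\le|N_r|$. Obtain $v_e$ by moving both endpoints of $e$ to nearest points of $\hat N_r$, and take $D$ from (3) for $\hat N$.

Every edge contributes $O(\eta)\,d(e)$ to the cost, and $\langle D,X\rangle\le\eta^{-O(1)}d(P)$. At most $|H|$ scales contribute to $D$, each with trace $O(n)$. The markings $Y$ and $N$ are used only in the analysis. ∎

Now run online gradient ascent [Zin] over the convex set
$$\{X\in\mathcal K:\varepsilon^2d(H)+K\,d(P)=1\},$$
answering each iterate with a scheme from Claim C. The diameter of this set and the gradients are polynomially bounded. After polynomially many rounds, the average regret is at most 1.

We thus obtain a polynomial-length list of schemes $\sigma$ whose uniform average satisfies
$$\mathbb E_\sigma\operatorname{cost}_\sigma(X)\le\Theta(X):=2\varepsilon^2d(H)+2K\,d(P)\qquad\text{for all }X\in\mathcal K.\tag{9}$$
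Let $H_1$ consist of the edges that are straight in at least half of these schemes, and let $H_2=H\setminus H_1$. We halve the two sets separately.

### 5.2 Halving $H_2$

For $e\in H_2$, let $\bar v_e$ be the average of $v_e$ over the schemes in which $e$ is spectral. Put $\bar D=2\mathbb E_\sigma D$. By convexity and (9),
$$\bar v_e\bar v_e^\top\preceq\bar D,\qquad\sum_{e\in H_2}\|\bar v_e-b_e\|_X^2+\langle\bar D,X\rangle\le2\Theta(X).$$

Apply Lemma 3 with $y_e=1/2$ and $\Delta=1$. The first family is $(\bar v_e,\bar D)$. The second assigns to $e$ the unit coordinate vector of its group, with the identity as its matrix.

The bounds in Lemma 3 are two-sided, so they hold both for the selected set and for its complement. Let $H_2'$ be the one with larger prize. It has at most $\frac{1+\varepsilon}2|H_2\cap g|+C_0/\varepsilon$ edges in each group $g$.

Use $\|u+v\|_X^2\le(1+\varepsilon)\|u\|_X^2+(1+1/\varepsilon)\|v\|_X^2$ to pass from $b_e$ to $\bar v_e$ and back. This gives
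$$d(H_2')\le\tfrac12(1+\varepsilon)^3d(H_2)+O(\Theta(X)/\varepsilon).\tag{10}$$

### 5.3 Halving $H_1$

For $e\in H_1$, put $\omega_e=1/\Pr_\sigma[e\text{ is straight}]\in[1,2]$. Sample $Z\subseteq H_1$ by including each edge with probability $1/2$, four-wise independently. Put $K'=6/(\eta\varepsilon^5)$.

Fix a scheme. A *segment* $\pi$ is the chain of all gaps lying between two nested gaps, inclusive. Let $H(\pi)$ be the set of straight edges of $H_1$ whose run uses a gap of $\pi$. A run uses at most one such gap.

Call a gap *overloaded* if it is the smallest member of a segment $\pi$ with
$$\omega(Z\cap H(\pi))>(\tfrac12+\varepsilon)\,\omega(H(\pi))+K'.$$
For a fixed smallest member, the sets $H(\pi)$ are nested, so there is at most one of each size $j$. By the fourth moment inequality, a gap is overloaded with probability at most
$$\sum_{j\ge1}\frac{3j^2}{(\varepsilon j+K')^4}\le\frac3{\varepsilon^3K'}.\tag{11}$$
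A straight edge *fails* in the scheme if its run contains an overloaded gap. This has probability at most $\varepsilon^2$.

Obtain $H_1'$ from $Z$ by deleting:

* each edge that fails in more than an $\varepsilon$ fraction of the schemes in which it is straight;
* all edges of each group $g$ with $|Z\cap g|>(\frac12+\varepsilon)|H_1\cap g|+K'$.

For a given edge, each of these events has probability at most $\varepsilon$. This follows from Markov's inequality for the first and from the calculation (11) for the second. So $\mathbb E\,p(H_1')\ge(\frac12-2\varepsilon)\,p(H_1)$. Enumerating a four-wise independent sample space of polynomial size finds an outcome attaining this bound.

We now bound the cuts, for every outcome. Fix $X=X_U$ and a scheme. The *trace* of a gap is the set of edges of $P\cap\delta(U)$ lying in it. The nonempty traces form a laminar family, so there are at most $2d(P)$ of them. The gaps with a given nonempty trace form a segment.

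The ends of a gap are separated by $U$ exactly when its trace has odd size. Hence the separated gaps form a disjoint union of at most $2d(P)$ segments. The number of these segments used by the run of $e$ is $t_e$.

In each such segment $\pi$, consider the part from its smallest non-overloaded gap upwards. Every sampled, non-failing edge that uses $\pi$ uses this part. These edges therefore have total weight at most $(\frac12+\varepsilon)\omega(H(\pi))+K'$. If all gaps of $\pi$ are overloaded, there are no such edges. Summing over the segments gives
$$\sum_{\substack{e\in Z\text{ straight}\\ \text{and not failing}}}\omega_e(t_e+s_e)\le(\tfrac12+\varepsilon)\sum_{e\in H_1\text{ straight}}\omega_e(t_e+2s_e)+2K'd(P).$$

Average over the schemes. Each $e\in H_1'$ contributes at least $(1-\varepsilon)d(e)$ to the average of the left side. By (9),
$$(1-\varepsilon)\,d(H_1')\le(\tfrac12+\varepsilon)\big(d(H_1)+2\Theta(X)\big)+2K'd(P).\tag{12}$$

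Put $H'=H_1'\cup H_2'$. Since $\Theta(X)/\varepsilon=2\varepsilon d(H)+\varepsilon^{-O(1)}d(P)$, inequalities (10) and (12) give the cut bound of Lemma 10. Adding the prize and group bounds for the two parts gives the other two conclusions. ∎

## 6. Proof of the main results

Both deductions follow [BZ]. In the first, we relax coordinate bounds instead of cut bounds. This avoids a linear program with a constraint for every cut.

**Proof of Theorem 1.** Let $\alpha$ be the constant of Proposition 9, and let $z$ be an optimal solution of
$$\min\{c^\top z:\ z\in Q,\ z\le x/\alpha\}.$$
Let $p\ge0$ be optimal multipliers for the constraints $z\le x/\alpha$. Both $z$ and $p$ are computable in polynomial time. By duality, $z$ minimizes $c+p$ over $Q$. By complementary slackness, $\alpha\,p^\top z=p^\top x$.

Apply Propositions 7 and 9 to $z$, obtaining a tree $T_0\in\Phi(z)$ and a set $I$. In each graph $G_S$ associated with $z$, the set $I$ is a forest and $T_0$ is a spanning tree. Extend $I$ by edges of $T_0$ to a spanning tree in each $G_S$. The result is a tree $T\in\Phi(z)$ with $I\subseteq T\subseteq I\cup T_0$.

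For every cut,
$$|T\cap\delta(U)|=O(z(\delta(U)))=O(x(\delta(U))).$$
Moreover, $p(T)\ge p(I)\ge\alpha\,p^\top z=p^\top x$. The objective $c+p$ is constant on $\Phi(z)$, so
$$c(T)=(c+p)^\top z-p(T)\le(c+p)^\top x-p^\top x=c^\top x.\qquad∎$$

**Proof of Corollary 2.** Consider the system in the variable $c$ given by $c^\top(\chi^T-x)\ge1$ for all $\kappa$-thin spanning trees $T$. For every rational $c$, Theorem 1 finds a violated inequality.

The ellipsoid method therefore produces an infeasible subsystem of polynomial size. By the separating hyperplane theorem, $x$ is a convex combination of the trees in this subsystem. A linear program finds the coefficients. ∎

## References

* **[AGMOS]** A. Asadpour, M. Goemans, A. Mądry, S. Oveis Gharan, A. Saberi. An $O(\log n/\log\log n)$-approximation algorithm for the asymmetric traveling salesman problem. *Oper. Res.* 65, 2017.
* **[AO]** N. Anari, S. Oveis Gharan. Effective-resistance-reducing flows, spectrally thin trees, and asymmetric TSP. FOCS 2015.
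* **[BZ]** J. Blauth, R. Zenklusen. A framework for cost-preserving rounding with applications to laminar thin trees. arXiv:2611.18399, 2026.
* **[CVZ]** C. Chekuri, J. Vondrák, R. Zenklusen. Dependent randomized rounding via exchange properties of combinatorial structures. FOCS 2010.
* **[EJ]** E. Ezeunala, H. Jiang. Kadison–Singer in deterministic polynomial time. arXiv:2609.17266, 2026.
* **[GLS]** M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization.* Springer, 1988.
* **[Jon]** P. Jones. Rectifiable sets and the traveling salesman problem. *Invent. Math.* 102, 1990.
* **[Kha]** L. Khachiyan. Rounding of polytopes in the real number model of computation. *Math. Oper. Res.* 21, 1996.
* **[KLS]** R. Kyng, K. Luh, Z. Song. Four deviations suffice for rank 1 matrices. *Adv. Math.* 375, 2020.
* **[KO]** N. Klein, N. Olver. Thin trees for laminar families. FOCS 2023.
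* **[KW]** J. Kiefer, J. Wolfowitz. The equivalence of two extremum problems. *Canad. J. Math.* 12, 1960.
* **[LeS]** H. Le, S. Solomon. A unified framework for light spanners. STOC 2023.
* **[LS]** A. Linhares, C. Swamy. Approximating min-cost chain-constrained spanning trees: a reduction from weighted to unweighted problems. IPCO 2016.
* **[LSV]** L. Lovász, J. Spencer, K. Vesztergombi. Discrepancy of set-systems and matrices. *European J. Combin.* 7, 1986.
* **[OAI]** OpenAI. *The strong thin tree conjecture* and *A polynomial-time construction of strong thin trees.* Preprints, September 2026, github.com/openai/math.
* **[Schr]** A. Schrijver. *Combinatorial Optimization.* Springer, 2003.
* **[Schu]** R. Schul. Bi-Lipschitz decomposition of Lipschitz functions into a metric space. arXiv:math/0702630.
* **[SL]** M. Singh, L. C. Lau. Approximating minimum bounded degree spanning trees to within one of optimal. *J. ACM* 62, 2015.
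* **[Var]** K. Varadarajan. Weighted geometric set cover via quasi-uniform sampling. STOC 2010.
* **[Zin]** M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. ICML 2003.
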